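\documentclass[12pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hyperfootnotes=false]{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm0}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definit}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{hyp}[prop]{Hypothesis}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qp}{\Q_p}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\tT}{\widetilde{\mathbb{T}}}
\newcommand{\tm}{\widetilde{\mathfrak m}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
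\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fR}{\mathfrak R}
\newcommand{\fX}{\mathfrak X}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\unr}{\mathrm{unr}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\pdR}{\mathrm{pdR}}
\newcommand{\dif}{\mathrm{dif}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\tri}{\mathrm{tri}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Der}{\mathrm{Der}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\smat}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}

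\title{Eigencurves and the Hodge filtration of crystalline representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $K$ be a finite extension of $\Qp$ and let $\rho$ be the $p$-adic Galois representation attached to an automorphic representation of a definite unitary group. Suppose that $\rho$ is crystalline, with generic Frobenius eigenvalues, at a $p$-adic place where the group is $\GL_n(K)$. Breuil and Ding proved, under the Taylor--Wiles hypotheses, that the $\rho$-eigenspace of the completed $H^0$ determines the filtered $\varphi^f$-modules of $\rho$ at this place, hence the local Galois representation when $K=\Qp$. We give a short proof, which finds these filtered modules inside a Lie algebra cohomology group of the eigenspace. It uses one-parameter families of automorphic forms and the vanishing of the adjoint Selmer group. It treats critical and non-critical refinements together, and needs no hypothesis on $p$ or on the residual representation.
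\end{abstract}

\tableofcontents

\section{Introduction}

Let $p$ be a prime and $n\geq 2$. Consider an automorphic representation $\pi$ with $p$-adic Galois representation $\rho$, and a place $\wp\mid p$ at which the ambient group is $\GL_n(K)$. The local factor $\pi_\wp$ and the weight of $\pi$ record the Weil--Deligne representation and the Hodge--Tate weights of $\rho$ at $\wp$. They do not record the position of the Hodge filtration. The eigenspace of $\pi$ in completed cohomology is a much larger representation of $\GL_n(K)$, and one expects it to contain this missing information.

For $\GL_2(\Qp)$ this is known from the $p$-adic Langlands correspondence (\cite{Br10}, \cite{Co10}, \cite{Em11}). For arbitrary $n$, on definite unitary groups, the crystalline case was first treated by Ding \cite{Di25} when all refinements are non-critical. Breuil and Ding \cite{BD25} then allowed any Hodge filtration. Later work in the non-critical case concerns potentially crystalline and semi-stable representations (\cite{He26a}, \cite{He26b}) and the link with $(\varphi,\Gamma)$-modules (\cite{Ao26}). This paper has two purposes:
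\begin{enumerate}[label=(\roman*)]
\item to give a short proof of \cite[Thm.~1.1]{BD25};
\item to replace the Taylor--Wiles hypotheses in that theorem by an irreducibility condition in characteristic $0$.
\end{enumerate}

Let $F$ be a CM field with maximal totally real subfield $F^+\neq\Q$, such that the $p$-adic places of $F^+$ split in $F$. Let $G$ be a definite unitary group in $n$ variables for $F/F^+$. Fix a place $\wp\mid p$ of $F^+$ and a place $\widetilde\wp$ of $F$ above it, and put $K=F^+_\wp=F_{\widetilde\wp}$. Let $\widehat S$ be the space of $p$-adic automorphic forms on $G$, with coefficients in a large finite extension $E$ of $\Qp$, completed at $\wp$, with fixed tame level and fixed weights and types at the other $p$-adic places (see \S~\ref{sec:global}). Let $\pi$ be an automorphic representation contributing to $\widehat S$, with Hecke ideal $\fm$ and Galois representation $\rho$.

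We assume that $r:=\rho\vert_{\Gal(\overline K/K)}$ is crystalline. For each embedding $\sigma:K\hookrightarrow E$, the module $D_{\cris}(r)$ gives an $n$-dimensional filtered $\varphi^f$-module $D_\sigma$ over $E$, where $p^f$ is the order of the residue field of $K$. We assume that the eigenvalues of $\varphi^f$ satisfy $\varphi_j\varphi_k^{-1}\notin\{1,p^f\}$ for $j\neq k$. Let $\Pi$ be the space of locally $\Qp$-analytic vectors of $\widehat S[\fm]$.

\begin{thm0}[Corollary \ref{cor:main}]\label{thm:intro}
Assume that $\rho$ is absolutely irreducible on $\Gal(\overline F/F(\zeta_{p^\infty}))$. Then the isomorphism class of the $\GL_n(K)$-representation $\Pi$, and a fortiori that of $\widehat S[\fm]$, determines the filtered $\varphi^f$-module $D_\sigma$ up to isomorphism for every $\sigma$. If $K=\Qp$, it determines $r$.
\end{thm0}

The Taylor--Wiles hypotheses imply ours (Remark \ref{rem:TW}), so Theorem \ref{thm:intro} contains \cite[Thm.~1.1]{BD25}. Breuil and Ding reach their theorem by constructing an explicit finite length representation and embedding it in $\Pi$. That embedding \cite[Thm.~1.5]{BD25} is further information on the structure of $\Pi$, which we neither use nor reprove. Instead we read $D_\sigma$ from $\Pi$ directly.

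The locally algebraic vectors of $\Pi$ form $m\geq 1$ copies of an irreducible representation $\pi_{\alg}$. In \S~\ref{sec:recipe} we attach to any locally analytic representation with this property a vector space $\bD_\sigma(\Pi)$, with subspaces indexed by the Frobenius eigenvalues and by the Hodge--Tate weights.

\begin{thm0}[Theorem \ref{thm:main}]
Under the hypothesis of Theorem \ref{thm:intro}, $\bD_\sigma(\Pi)$ is a filtered $\varphi^f$-module isomorphic to $D_\sigma^{\oplus m}$.
\end{thm0}

We outline the proof. Write $\pi_\wp\otimes L$ and $\Pi_\sigma$ for the $\sigma$-analytic parts of $\pi_{\alg}$ and $\Pi$, let $H=\Hom_{\GL_n(K)}(\pi_\wp\otimes L,\Pi_\sigma)$ and $\fg=\mathfrak{gl}_n(E)$, and consider
\[\cE=\Hom_{\GL_n(K)}\big(\pi_\wp,\Ext^1_{\fg}(L,\Pi_\sigma)\big).\]
There are three steps.
\begin{enumerate}[label=(\roman*)]
\item The space $\cE$ embeds in $H\otimes\Der$, where $\Der$ is the tangent space of the Hecke algebra at $\fm$. This is formal: the locally analytic vectors of $\widehat S$ have no $H^1(\fg,-)$, and Hecke operators act semisimply on classical forms.
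\item For a set $I$ of $i$ Frobenius eigenvalues, restriction to the $i$-th maximal parabolic subalgebra defines a subspace $\cE_I\subset\cE$. Its elements are tangent to a one-parameter family of automorphic forms, in which only the first $i$ weights at $\sigma$ move.
\item A tangent vector to this family deforms $\rho$, and Fontaine's operator turns the deformation into an endomorphism of $D_\sigma$. Nothing is lost, because the adjoint Selmer group vanishes. The endomorphism lies in an explicit space $\cN_I$, which is a line when the span of the eigenvectors in $I$ meets the codimension $i$ step of the Hodge filtration in dimension at most $1$. For such $I$ the family is therefore smooth, and $\cE_I=H\otimes\cN_I$.
\end{enumerate}
Ten lines of linear algebra then recover the Hodge filtration from the lines $\cN_I$.

Several of these ideas come from earlier work. Ding \cite{Di25} discovered that the Hodge filtration is encoded in the linear relations between extension classes attached to different refinements. From \cite{BD25} we take the comparison of these classes with endomorphisms of $D_\sigma$, the use of maximal parabolic families (see also \cite{Wu24}) and of their smooth points, and the way of reading the filtration, of which Lemma \ref{lem:linear} is a variant. Wu's appendix to \cite{BD25} relates an extension group to a normal space in a deformation ring, which is close in spirit to (i). Bounding tangent spaces of eigenvarieties by Selmer groups is the method of \cite{BC09} and, at critical points, of \cite{Be12} and \cite{Ber20}. Computing extension classes by differentiating families is familiar from $\mathcal L$-invariants, see for instance \cite{GR22}.

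What is new is the intrinsic definition of the spaces $\cE_I$. Because of it we never have to identify a subrepresentation of $\Pi$. This removes from the proof the Orlik--Strauch representations and their extension groups, the adjunction formulas, the companion constituents and their multiplicities, the local model of the trianguline variety, and the patched completed cohomology. Besides the standard theory of automorphic forms and their families, we use two deep results. One is the global triangulation theorem of \cite{KPX14}, in the form of Theorem \ref{thm:tri}. The other is Thorne's vanishing theorem \cite{Th22}, whose proof uses Taylor--Wiles patching in fixed weight (for earlier versions see \cite{Al16}, \cite{NT23}). Neither says anything about the representation $\Pi$.

We close with notation. Let $\varpi$ be a uniformizer of $K$, $q=p^f$, and $\Sigma$ the set of the $[K:\Qp]$ embeddings $K\hookrightarrow E$. \emph{We fix $\sigma\in\Sigma$ throughout and use it to view $K$ inside $E$.} Uniformizers correspond to geometric Frobenius elements, and the cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$. The character $\unr(a)$ of $K^\times$ is unramified and sends $\varpi$ to $a$. For $h\in\Z^\Sigma$ we put $z^h=\prod_\tau\tau(z)^{h_\tau}$. If $s$ is a small element of an affinoid $E$-algebra we put $z^s=\exp(s\log z)$, where $\log\varpi=0$. A positive integer $k$ is called \emph{arithmetic} if $\exp(k\log z)=z^k$ for all $z\in\cO_K^\times$. This holds whenever $k$ is divisible by $q-1$ and by a large power of $p$.

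Let $\Iw\subset\GL_n(K)$ be the upper triangular Iwahori subgroup and $N_0\subset \Iw$ the subgroup of upper unipotent matrices. Let $T^+$ be the monoid of matrices $\diag(\varpi^{a_1},\dots,\varpi^{a_n})$ with $a_1\geq\dots\geq a_n$, and $t_0=\diag(\varpi^{n-1},\dots,\varpi,1)$. For $1\leq i\leq n-1$, let $P_i\subset\GL_n(K)$ be the standard parabolic subgroup of type $(i,n-i)$, $\fp_i\subset\fg$ its Lie algebra over $E$, and $\omega_i:P_i\to K^\times$ the determinant of the first block. Unadorned tensor products are over $E$.

\section{The filtered module \texorpdfstring{$\bD_\sigma(\Pi)$}{D(Pi)}}

In this section everything is local. We study certain endomorphisms of $D_\sigma$, show that they arise from curves of Galois representations, and define $\bD_\sigma(\Pi)$.

\subsection{Preliminary material}\label{sec:prel}

We fix the local data and recall the associated locally algebraic representation.\bigskip

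Let $r$ be an $n$-dimensional crystalline representation of $\Gal(\overline K/K)$ over $E$, with Hodge--Tate weights $h_{1,\tau}>\dots>h_{n,\tau}$ for $\tau\in\Sigma$. Put $h_j=(h_{j,\tau})_\tau$ and $D_\tau=D_{\mathrm{dR}}(r)\otimes_{K\otimes_{\Qp}E,\tau}E$. We assume that the eigenvalues $\varphi_1,\dots,\varphi_n$ of $\varphi^f$ on $D_\sigma$ lie in $E$ and satisfy
\begin{equation}\label{eq:gen}
\varphi_j\varphi_k^{-1}\notin\{1,q\}\quad\text{for }j\neq k.
\end{equation}
Let $e_1,\dots,e_n\in D_\sigma$ be corresponding eigenvectors. For $I\subset\{1,\dots,n\}$ put $D_I=\bigoplus_{j\in I}Ee_j$. For $1\leq i\leq n-1$ put $F_i=\Fil^{-h_{i+1,\sigma}}D_\sigma$, which has codimension $i$. A \emph{refinement} is an ordering $\fR=(\varphi_{j_1},\dots,\varphi_{j_n})$ of the eigenvalues. It is \emph{compatible} with $I$ if $I=\{j_1,\dots,j_{|I|}\}$.

Let $P$ be $\GL_n(K)$ or one of the $P_i$, let $V$ be a representation of $P$ and $V'$ a representation of $\GL_n(K)$. The monoid $T^+$ acts on $\Hom_{P\cap\Iw}(V,V')$ by the double coset operators
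\[U_t\phi=\sum_{u\in N_0/tN_0t^{-1}}(ut)\circ\phi\circ(ut)^{-1}.\]
For $P=\GL_n(K)$ and $V$ trivial these are the usual operators on $\Iw$-fixed vectors.

By (\ref{eq:gen}) there is a unique irreducible smooth representation $\pi_\wp$ of $\GL_n(K)$ with an $\Iw$-fixed vector on which $U_t$ acts, for $t=\diag(t_1,\dots,t_n)$, by
\begin{equation}\label{eq:satake}
\prod_{j=1}^n\unr(\varphi_jq^{1-j})(t_j).
\end{equation}
It is an irreducible unramified principal series, and we call the $\varphi_j$ its \emph{parameters}. The space $\pi_\wp^{\Iw}$ is the direct sum of $n!$ eigenlines $Ef_{\fR}$, whose eigenvalues are given by (\ref{eq:satake}) with the $\varphi_j$ ordered according to $\fR$.

Put $\lambda_{j,\tau}=h_{j,\tau}+j-1$ and let $L(\lambda_\tau)$ be the $\tau$-algebraic representation of highest weight $\lambda_\tau$. We write $\lambda=\lambda_\sigma$ and
\[L=L(\lambda),\qquad L^\sigma=\bigotimes_{\tau\neq\sigma}L(\lambda_\tau),\qquad \pi_{\alg}=\pi_\wp\otimes L\otimes L^\sigma.\]
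The representation $\pi_{\alg}$ determines the $\varphi_j$ and the $h_{j,\tau}$. Let $\ell\in L$ be a highest weight vector and $L_i\subset L$ the $P_i$-subrepresentation it generates.

\subsection{The spaces \texorpdfstring{$\cN_I$}{NI}}

We define some spaces of endomorphisms of $D_\sigma$ whose relative position encodes the Hodge filtration.\bigskip

For $1\leq i\leq n-1$, let $\fr_i$ be the space of $u\in\End_E(D_\sigma)$ which vanish on $F_i$ and induce a scalar $c(u)$ on $D_\sigma/F_i$. Note that $\tr u=i\,c(u)$. For $|I|=i$ define
\[\cN_I=\{u\in\fr_i\ :\ u(D_\sigma)\subset D_I,\ \ u\vert_{D_I}=c(u)\},\qquad d_I=\dim_E(D_I\cap F_i).\]

\begin{lem}\label{lem:linear}\
\begin{enumerate}[label=(\roman*)]
\item If $d_I\leq 1$, then $\cN_I$ is a line.
\item The lines $\cN_I$ with $|I|=i$ and $d_I\leq 1$ span $\fr_i$.
\item There is an isomorphism $D_\sigma\xrightarrow{\sim}\fr_1$ which sends $Ee_j$ onto $\cN_{\{j\}}$ for all $j$, and $F_i$ onto $\{u\in\fr_1\cap\fr_i:\tr u=0\}$ for all $i$.
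\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $\gamma:D_I\to D_\sigma/F_i$ be the projection. Its kernel and cokernel have dimension $d_I$. An element of $\cN_I$ is a map $\beta:D_\sigma/F_i\to D_I$ such that $\beta\gamma$ and $\gamma\beta$ are the same scalar $c$. If $d_I=0$ this means $\beta=c\gamma^{-1}$. If $d_I=1$ it means $c=0$ and $\beta\in\Hom_E(\operatorname{coker}\gamma,\ker\gamma)$.

(ii) Choose $J$ with $D_\sigma=D_J\oplus F_i$, and let $\mathrm{pr}=\sum_{j\in J}a_j\otimes e_j$ be the projector onto $D_J$ along $F_i$. It spans $\cN_J$. The $a_j$ form a basis of the dual of $D_\sigma/F_i$, and the $g_k=e_k-\mathrm{pr}(e_k)$ for $k\notin J$ form a basis of $F_i$. So $\mathrm{pr}$ and the $a_j\otimes g_k$ span $\fr_i$. Fix $j\in J$ and $k\notin J$, and put $I=(J\setminus\{j\})\cup\{k\}$, so that $d_I\leq1$. Let $c=a_j(e_k)$ and $u=c\,\mathrm{pr}+a_j\otimes g_k\in\fr_i$. Then $u(e_l)=ce_l$ for $l\in I$, and $u(e_j)=ce_j+g_k\in D_I$. Hence $u\in\cN_I$.

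(iii) Let $a$ be a linear form with kernel $F_1$, and send $d$ to $a\otimes d$. The first property is clear. An element $a\otimes d$ lies in $\fr_i$ and has trace $0$ if and only if it induces $0$ on $D_\sigma/F_i$, that is, if and only if $d\in F_i$.
\end{proof}

\subsection{Curves of Galois representations}

We show that the tangent vectors to certain curves through $r$ give elements of $\cN_I$.\bigskip

We first recall Fontaine's operator (\cite[\S\S~3,~4]{Fo04}, \cite[\S\S~3.1--3.3]{BHS19}). In this subsection $t$ is Fontaine's period. Let $r_C$ be a deformation of $r$ to a local Artinian $E$-algebra $C$. The $\tau$-component $D_{\pdR}(r_C)_\tau$ of $(B_{\mathrm{dR}}[\log t]\otimes_{\Qp}r_C)^{\Gal(\overline K/K)}$ is a free $C$-module lifting $D_\tau$. It has a filtration by direct summands lifting the Hodge filtration, and a nilpotent endomorphism $\nu$ preserving this filtration. All this commutes with base change, and $r_C$ is de Rham if and only if $\nu=0$ for every $\tau$. If $r_C$ is a first order deformation $v\in\Ext^1(r,r)$, then $\nu=\epsilon\,\nu_\tau(v)$ for a linear map
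\[\nu_\tau:\Ext^1(r,r)\longrightarrow\End_E(D_\tau).\]

The operator $\nu$ can be read from the Sen--Fontaine module $D^+_{\dif}$ and its connection $\nabla$. With $K_\infty=K(\zeta_{p^\infty})$, for $N\geq1$ we have
\begin{equation}\label{eq:dif}
D^+_{\dif}(r_C)_\tau/t^N\cong\bigoplus_{a\in\Z}K_\infty\otimes_K t^a\big(\Fil^{-a}/\Fil^{N-a}\big)D_{\pdR}(r_C)_\tau,
\end{equation}
and $\nabla$ acts by $a+\nu$ on the $a$-th summand. The same formula holds, with $\nu=0$, for any de Rham representation. For a family of representations over an affinoid algebra, $D^+_{\dif}/t^N$ is defined at a finite level of $K_\infty/K$ as a finite projective module, and it commutes with base change together with $\nabla$ (\cite[\S~4]{BeCo08}, \cite[\S~1]{Li15}).

Next, choose a basis in which $r$ is integral, with reduction $\overline r$. Let $\fX_{\overline r}$ be the rigid space of lifts of $\overline r$. The trianguline variety $X_{\tri}(\overline r)$ is a closed subspace of the space of pairs $(r',\delta)$, where $r'\in\fX_{\overline r}$ and $\delta=(\delta_1,\dots,\delta_n)$ is a family of continuous characters of $K^\times$. Write $\cR_C$ for the Robba ring of $K$ with coefficients in $C$. We need only the following consequences of \cite{KPX14} and of the density of non-critical crystalline points.

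\begin{thm}\label{thm:tri}\
\begin{enumerate}[label=(\roman*)]
\item {\rm(\cite[\S~2.2]{BHS17})} Let $r'\in\fX_{\overline r}$ be crystalline with weights $h'_{1,\tau}>\dots>h'_{n,\tau}$, and let $(\varphi'_j)$ be any ordering of its Frobenius eigenvalues. Then $(r',(\unr(\varphi'_j)z^{h'_j})_j)$ lies in $X_{\tri}(\overline r)$.
\item {\rm(\cite[\S\S~3.3, 3.4, Prop.~3.7.1--3.7.3]{BHS19})} Let $(r_C,\delta_C)$ be a point of $X_{\tri}(\overline r)$ with values in a local Artinian $E$-algebra $C$, lifting $(r,\delta)$ with $\delta_j=\unr(\varphi_j)z^{h_j}$. Then the triangulation of $D_{\rig}(r)[1/t]$ given by $(\varphi_1,\dots,\varphi_n)$ lifts uniquely to $D_{\rig}(r_C)[1/t]$. Its graded pieces are the $\cR_C(\delta_{C,j})[1/t]$, and $\delta_C$ is the only lift of $\delta$ with this property. The triangulation induces a $\nu$-stable flag of direct summands of $D_{\pdR}(r_C)_\sigma$ lifting $(D_{\{1,\dots,j\}})_j$. On its $j$-th graded piece, $\nu$ is the $\sigma$-weight of $\delta_{C,j}\delta_j^{-1}$.
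\end{enumerate}
\end{thm}

\begin{prop}\label{prop:local}
Let $1\leq i\leq n-1$ and $I=\{1,\dots,i\}$. Let $X$ be a reduced affinoid over $E$ and $x\in X(E)$. Suppose given
\begin{enumerate}[label=(\alph*)]
\item a family $r_X$, coming from a morphism $X\to\fX_{\overline r}$, whose fibre at $x$ is $r$;
\item a small non-zero-divisor $s\in\cO(X)$ with $s(x)=0$;
\item units $\Phi_1,\dots,\Phi_n\in\cO(X)$ with $\Phi_j(x)=\varphi_j$.
\end{enumerate}
Assume that, at a Zariski-dense set of points $x'$, the value $k=s(x')$ is an arithmetic integer and $r_{x'}$ is crystalline, with Frobenius eigenvalues
\begin{equation}\label{eq:eigen}
\varpi^{-k}\Phi_1(x'),\ \dots,\ \varpi^{-k}\Phi_i(x'),\ \Phi_{i+1}(x'),\ \dots,\ \Phi_n(x')
\end{equation}
and with the weights obtained from those of $r$ by adding $k$ to $h_{1,\sigma},\dots,h_{i,\sigma}$. Let $v$ be a tangent vector to $X$ at $x$, and $r_v$ the corresponding deformation of $r$. Then:
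\begin{enumerate}[label=(\roman*)]
\item $\nu_\tau(r_v)=0$ for $\tau\neq\sigma$;
\item $\nu_\sigma(r_v)\in\cN_I$ and $\tr\nu_\sigma(r_v)=i\,v(s)$;
\item if $r_v$ is the trivial deformation, then $v(s)=v(\Phi_1)=\dots=v(\Phi_n)=0$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\widehat\cO$ be the completed local ring of $X$ at $x$. Passing to the limit over its Artinian quotients gives free $\widehat\cO$-modules $\mathbf D_\tau$ lifting $D_\tau$, with a filtration and an operator $\nu$. Let $\mathbf F_i\subset\mathbf D_\sigma$ be the step lifting $F_i$.\bigskip

\textbf{Step 1}: We prove (i).\\
Let $\tau\neq\sigma$ and $N=h_{1,\tau}-h_{n,\tau}+1$. Let $Q$ be the monic polynomial with simple roots at the integers $h_{j,\tau}+b$, for $1\leq j\leq n$ and $0\leq b<N$. By (\ref{eq:dif}), $Q(\nabla)$ vanishes on $D^+_{\dif}(r_{x'})_\tau/t^N$ for every $x'$ in the dense set. Since $X$ is reduced, it vanishes on $D^+_{\dif}(r_X)_\tau/t^N$. Now apply (\ref{eq:dif}) over the Artinian quotients of $\widehat\cO$. The summand $a=h_{1,\tau}$ gives $Q(a+\nu)=0$ on $\mathbf D_\tau$. As $a$ is a simple root of $Q$, we get $\nu=0$.\bigskip

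\textbf{Step 2}: We show that $\nu=0$ on $\mathbf F_i$ and $\nu=s$ on $\mathbf D_\sigma/\mathbf F_i$.\\
For $N\geq1$, let $Q_1$ (resp.~$Q_2$) have simple roots at the integers $h_{j,\sigma}+b$ with $0\leq b<N$ and $j\leq i$ (resp.~$j>i$). The argument of Step 1 gives
\[Q_1(\nabla-s)\,Q_2(\nabla)=0\quad\text{on }D^+_{\dif}(r_X)_\sigma/t^N.\]
Take $a=h_{i+1,\sigma}$ and $N=a-h_{n,\sigma}+1$. The $a$-th summand of (\ref{eq:dif}) corresponds to $\mathbf F_i$, and $a$ is a root of $Q_2$ but not of $Q_1$. So $\nu=0$ on $\mathbf F_i$. Take next $a=h_{1,\sigma}$ and $N=a-h_{i+1,\sigma}$. The $a$-th summand corresponds to $\mathbf D_\sigma/\mathbf F_i$, and $a$ is a root of $Q_1$ but not of $Q_2$. So $\nu=s$ on $\mathbf D_\sigma/\mathbf F_i$. In particular $\nu(\nu-s)=0$ on $\mathbf D_\sigma$.\bigskip

\textbf{Step 3}: We prove (ii) and (iii).\\
Put $\delta_j=\unr(\Phi_j)z^{h_j}z^s$ for $j\leq i$ and $\delta_j=\unr(\Phi_j)z^{h_j}$ for $j>i$. By Theorem \ref{thm:tri}(i) the pair $(r_X,\delta)$ maps the dense set into $X_{\tri}(\overline r)$, hence maps the reduced space $X$ into it. The uniqueness statements in Theorem \ref{thm:tri}(ii) give (iii).

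The same theorem gives a $\nu$-stable direct summand $\mathbf D_I\subset\mathbf D_\sigma$ lifting $D_I$. On $\mathbf D_I$ the operator $\nu$ is triangular with diagonal entries $s$, and on $\mathbf D_\sigma/\mathbf D_I$ it is triangular with diagonal entries $0$. Since $s$ is not a zero-divisor in $\widehat\cO$, the operator $\nu$ is injective on $\mathbf D_I$, and $\nu-s$ is injective on $\mathbf D_\sigma/\mathbf D_I$. From $\nu(\nu-s)=0$ we deduce that $\nu=s$ on $\mathbf D_I$ and $\nu=0$ on $\mathbf D_\sigma/\mathbf D_I$. Specializing these two identities and those of Step 2 along $v:\widehat\cO\to E[\epsilon]/(\epsilon^2)$, we find that $\nu_\sigma(r_v)$ lies in $\cN_I$, with scalar $v(s)$.
\end{proof}

\subsection{Definition of \texorpdfstring{$\bD_\sigma(\Pi)$}{D(Pi)}}\label{sec:recipe}

We define $\bD_\sigma(\Pi)$ in terms of the actions of $\GL_n(K)$ and of its Lie algebra on $\Pi$.\bigskip

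Let $\Pi$ be a locally $\Qp$-analytic representation of $\GL_n(K)$ whose locally algebraic vectors are isomorphic to $\pi_{\alg}^{\oplus m}$, with $m\geq1$. Then $\Pi$ determines $\pi_\wp$, $L$ and $L^\sigma$. Write $\mathfrak{gl}_n(K)\otimes_{\Qp}E=\fg\times\fg^\sigma$, where $\fg$ is the factor at $\sigma$. Let $\zeta\in U(\fg)$ be the identity matrix minus the scalar by which this matrix acts on $L$. Put
\[\Pi_\sigma=\Hom_{\fg^\sigma}(L^\sigma,\Pi)[\zeta],\qquad \cE=\Hom_{\GL_n(K)}\big(\pi_\wp,\Ext^1_\fg(L,\Pi_\sigma)\big).\]
Here $\Ext^1_\fg(L,\Pi_\sigma)=H^1(\fg,\Hom_E(L,\Pi_\sigma))$ is computed in abstract $\fg$-modules and carries the natural action of $\GL_n(K)$. Let $\cE^0\subset\cE$ be the subspace of maps whose values are extensions killed by $\zeta$.

Let $\widetilde L_i=L_i\otimes E[s]/(s^2)$, with the action of $P_i$ twisted by the character $\omega_i^s=1+s\log\omega_i$. The map $\widetilde L_i\twoheadrightarrow L_i\subset L$ induces
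\begin{equation}\label{eq:res}
\Ext^1_\fg(L,\Pi_\sigma)\longrightarrow\Ext^1_{\fp_i}(\widetilde L_i,\Pi_\sigma).
\end{equation}
For a refinement $\fR$, let $\cE_{\fR,i}$ be the space of $\eta\in\cE$ such that $\eta(f_\fR)$ is in the kernel of (\ref{eq:res}). For $|I|=i$, let $\cE_I$ be the sum of the $\cE_{\fR,i}$ over the refinements compatible with $I$. Finally put $\cE_i=\sum_{|I|=i}\cE_I$.

\begin{definit}\label{def:D}
We let $\bD_\sigma(\Pi)$ be the vector space $\cE_1=\sum_{j}\cE_{\{j\}}$, with the subspaces
\[\Fil^{-h_{1,\sigma}}=\cE_1,\qquad \Fil^{-h_{i+1,\sigma}}=\cE_1\cap\cE_i\cap\cE^0\quad(1\leq i\leq n-1).\]
Suppose that the sum of the $\cE_{\{j\}}$ is direct and that these subspaces are nested. We then view $\bD_\sigma(\Pi)$ as a filtered $\varphi^f$-module, with jumps at the $-h_{j,\sigma}$ and with $\varphi^f$ acting by $\varphi_j$ on $\cE_{\{j\}}$.
\end{definit}

By construction, $\bD_\sigma(\Pi)$ depends only on the isomorphism class of $\Pi$.

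\section{Local-global compatibility}

We compute $\bD_\sigma(\Pi)$ when $\Pi$ is a Hecke eigenspace in the completed $H^0$.

\subsection{The global setting}\label{sec:global}

We recall the facts we need on automorphic forms, and state the consequence of Thorne's theorem that we use.\bigskip

Let $F/F^+$, $G$, $\wp$, $\widetilde\wp$ and $K$ be as in the introduction. Thus $G\times_{F^+}F\cong\GL_n$, the group $G(F^+\otimes_\Q\mathbb R)$ is compact, and $\widetilde\wp$ identifies $G(F^+_\wp)$ with $\GL_n(K)$. Let $U^p=\prod_{v\nmid p}U_v$ be a tame level which is sufficiently small, in the sense that some $U_v$ is torsion free. Let $W$ be an irreducible locally algebraic representation of $U_p^\wp=\prod_{v\mid p,\,v\neq\wp}\GL_n(\cO_{F^+_v})$ over $E$. Define
\[\widehat S=\Big(\mathcal C^0\big(G(F^+)\backslash G(\mathbb A_{F^+}^\infty)/U^p,E\big)\otimes W\Big)^{U_p^\wp}.\]
This is a unitary Banach representation of $\GL_n(K)$. The spaces $\widehat S_{\xi,\tau}(U^\wp,E)$ of \cite{BD25} are of this form. Let $S$ be the set of finite places of $F^+$ which divide $p$, ramify in $F$, or at which $U^p$ is not hyperspecial. Let $\bT$ be the polynomial $E$-algebra on the usual Hecke operators $T_w^{(j)}$, where $w$ runs through the places of $F$ which are split over $F^+$ and not above $S$. It acts on $\widehat S$ and commutes with $\GL_n(K)$. The following facts are standard.
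\begin{enumerate}[label=(A\arabic*)]
\item As a representation of $\Iw$, $\widehat S$ is isomorphic to $\mathcal C^0(\Iw,E)^{\oplus d}$ for some $d$. Indeed, $U_p^\wp\times\Iw$ acts freely on the double quotient, with finitely many orbits.
\item Over $\overline{\Q}_p$, the locally algebraic vectors of $\widehat S$ are a direct sum of representations $\pi'_\wp\otimes\bigotimes_\tau L(\mu_\tau)$ coming from automorphic representations $\pi'$ of $G$, and $\bT$ acts on each summand by a character (\cite[\S~3.2]{Em06}).
\item Each $\pi'$ has a semisimple Galois representation $\rho_{\pi'}$ of $\Gal(\overline F/F)$, unramified outside $S$, with $\rho_{\pi'}^c\cong\rho_{\pi'}^\vee\otimes\varepsilon^{1-n}$. Up to universal non-zero constants, the eigenvalues of the $T_w^{(j)}$ are the coefficients of the characteristic polynomial of Frobenius at $w$. The representation $\rho_{\pi'}$ is de Rham above $p$. Its weights at $\widetilde\wp$ are the $\mu_{j,\tau}-j+1$, and its weights at the $p$-adic places not above $\wp$ depend only on $W$. If $\rho_{\pi'}$ is irreducible, the base change of $\pi'$ to $F$ is cuspidal and local-global compatibility holds at all finite places. In that case, for $(\varphi'_j)$ satisfying (\ref{eq:gen}), $\pi'_\wp$ has parameters $\varphi'_j$ if and only if $\rho_{\pi'}$ is crystalline at $\widetilde\wp$ with Frobenius eigenvalues $\varphi'_j$ (\cite[Cor.~5.3]{La11}, \cite[Thm.~2.1.1]{BLGGT14}, \cite{Ca12}, \cite{Ca14}).
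\end{enumerate}

Fix an automorphic representation $\pi$ as in (A2), with maximal ideal $\fm\subset\bT$ and Galois representation $\rho$, both defined over $E$. We assume that $r=\rho\vert_{\Gal(\overline K/K)}$ is crystalline and satisfies (\ref{eq:gen}), and we use the notation of \S~\ref{sec:prel} for it. From now on we also assume:

\begin{hyp}\label{hyp}
We have $F^+\neq\Q$, and $\rho$ is absolutely irreducible on $\Gal(\overline F/F(\zeta_{p^\infty}))$.
\end{hyp}

\begin{rem}\label{rem:TW}
The Taylor--Wiles hypotheses of \cite[\S~3.1]{BD25} imply Hypothesis \ref{hyp}. They require $F/F^+$ to be unramified at all finite places, which excludes $F^+=\Q$. They also require the image of $\Gal(\overline F/F(\zeta_p))$ under the reduction $\overline\rho$ to be adequate. The semisimple elements of an adequate group span the matrix algebra. They have order prime to $p$, so they lie in the image of $\Gal(\overline F/F(\zeta_{p^\infty}))$. Hence $\overline\rho$, and therefore $\rho$, is absolutely irreducible on this subgroup.
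\end{rem}

Let $\Pi$ be the space of locally $\Qp$-analytic vectors of $\widehat S[\fm]$. By (A2) and (A3) its locally algebraic vectors are $\pi_{\alg}^{\oplus m}$ with $m\geq1$, so \S~\ref{sec:recipe} applies. Put
\[Y=\Hom_E(L^\sigma,\widehat S),\qquad \tT=\bT[\zeta],\qquad \tm=(\fm,\zeta),\qquad \Der=\Hom_E(\tm/\tm^2,E),\]
and let $Y^{\an}\subset Y$ be the space of locally $\sigma$-analytic vectors. The polynomial algebra $\tT$ acts on $Y^{\an}$, and $\Pi_\sigma=Y^{\an}[\tm]$. The space $H=\Hom_{\GL_n(K)}(\pi_\wp\otimes L,\Pi_\sigma)$ has dimension $m$. Note that (A1) also holds for $Y$, since tensoring $\mathcal C^0(\Iw,E)$ with a finite dimensional representation gives a sum of copies of it.

Let $\cV$ be the vector space of first order deformations $v$ of $\rho$ which are unramified outside $S$, conjugate self-dual as in (A3), de Rham at the $p$-adic places not above $\wp$, and such that $\nu_\tau(v)=0$ for $\tau\neq\sigma$. Here $\nu_\tau$ is applied to the restriction to $\Gal(\overline K/K)$. The characteristic polynomials of Frobenius on $v$ define, as in (A3), a derivation $\partial_v:\bT\to E$ at $\fm$. We extend it to $\tT$ by $\partial_v(\zeta)=\tr\nu_\sigma(v)$.

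\begin{prop}\label{prop:selmer}
The linear maps $\partial:\cV\to\Der$ and $\nu_\sigma:\cV\to\End_E(D_\sigma)$ are injective.
\end{prop}
\begin{proof}
A deformation of the absolutely irreducible representation $\rho$ is determined by its trace. So $\partial$ is injective by the Chebotarev density theorem.

An element of the kernel of $\nu_\sigma$ is de Rham at all $p$-adic places, hence lies in the geometric Selmer group $H^1_{g,S}(F^+,\ad\rho)$. This group equals $H^1_f(F^+,\ad\rho)$, because the local components of a cuspidal representation of $\GL_n$ are generic (\cite[\S~1]{NT23}). Thorne's theorem \cite[Thm.~A]{Th22} states that $H^1_f(F^+,\ad\rho)=0$ if $\rho$ is attached to a polarizable, cuspidal, regular algebraic representation of $\GL_n(\mathbb A_F)$ and is irreducible over $\overline\Q_p$ on $\Gal(\overline F/F(\zeta_{p^\infty}))$. It applies by (A3) and Hypothesis \ref{hyp}.
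\end{proof}

\subsection{Eigencurves}\label{sec:curve}

For each refinement and each $i$ we construct a curve through $\pi$ and bound its tangent space. The construction is the usual one (\cite{Ch04}, \cite{Lo11}). We give the details because only part of the weight varies.\bigskip

Fix $1\leq i\leq n-1$ and a refinement $\fR$. After renumbering we may assume $\fR=(\varphi_1,\dots,\varphi_n)$, and we put $I=\{1,\dots,i\}$. Write $P=P_i$, $\omega=\omega_i$ and $P_0=P\cap\Iw$. Then $\Iw=N^-_1P_0$, where $N^-_1$ consists of the matrices $\overline n(z)=\smat{1&0\\z&1}$ with $z\in\varpi\mathrm M_{n-i,i}(\cO_K)$.

Let $A$ be the affinoid algebra of a small closed disc around $0$, with coordinate $s$, and let $C$ be $A$ or a quotient of $A$. Let $P$ act on $L_i\otimes C$ through the twist of $L_i$ by $\omega^s$. For a $C$-linear and $P_0$-equivariant map $\phi:L_i\otimes C\to Y\widehat\otimes C$, define a function $F_\phi$ on $\Iw\cdot P$ by
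\[F_\phi(gb)=g\circ\phi\circ b\qquad(g\in\Iw,\ b\in P).\]
We call $\phi$ \emph{analytic} if $F_\phi(\overline n(z))$ is a power series in $z/\varpi$ converging on the closed unit polydisc. Let $\cF(C)$ be the module of analytic $\phi$, and put $U=U_{t_0}$.

\begin{lem}\label{lem:oc}
If the disc is small enough, the following statements hold.
\begin{enumerate}[label=(\roman*)]
\item The module $\cF(C)$ is a finite direct sum of Tate algebras $C\langle z/\varpi\rangle$, compatibly with base change.
\item It is stable under $\bT$ and the $U_t$, and $U$ acts compactly on it.
\item If $F_\phi$ is only locally analytic, then $U^k\phi$ is analytic for $k$ large.
\end{enumerate}
\end{lem}
\begin{proof}
For $g=\smat{\alpha&\beta\\\gamma&\delta}\in\Iw$ we have $g\,\overline n(z)=\overline n(z')\,b$, with $b\in P_0$ and
\[z'=(\gamma+\delta z)(\alpha+\beta z)^{-1},\qquad\omega(b)=\det(\alpha+\beta z).\]
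On a small disc, $z'$, $b$ and $\omega(b)^s$ are convergent power series in $z/\varpi$ over $A$, depending continuously on $g$. So left translation by $\Iw$ preserves analyticity. Write $Y\cong\mathcal C^0(\Iw,E)^{\oplus d}$. Composing $F_\phi\vert_{N_1^-}$ with evaluation at $1\in\Iw$ identifies the maps $\phi$ with the continuous functions $N_1^-\to\Hom_E(L_i,C^{\oplus d})$. By what precedes, $\phi$ is analytic if and only if this function is. This proves (i).

For $g\in\Iw$ we have
\[F_{U_t\phi}(g)=\sum_{g'\in\Iw\,t\,\Iw/\Iw}g'\circ F_\phi(g'^{-1}g),\]
since both sides are left $\Iw$-equivariant and agree at $g=1$. Left translation by $t^{-1}$ multiplies each entry of $z$ by a power $\varpi^a$ with $a\geq0$, and $a\geq k$ when $t=t_0^k$. Restriction to a smaller polydisc is compact, so (ii) and (iii) follow.
\end{proof}

For $\iota\in H$, the map $l\mapsto\iota(f_\fR\otimes l)$ is an element of $\cF(A/s)$. It is killed by $\fm$, and $U_t$ acts on it by (\ref{eq:satake}). We apply Riesz theory to $U$ (\cite[Part A]{Col97}, \cite[\S\S~2--4]{Bu07}) and use that the local ring of the disc at $0$ is henselian. After shrinking the disc, we obtain a Hecke-equivariant direct factor $\cF^\flat$ of $\cF(A)$, finite free over $A$, such that $\cF^\flat/s$ is the generalized eigenspace of $\cF(A/s)$ for this system of eigenvalues.

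Let $\cH\subset\End_A(\cF^\flat)$ be the $A$-algebra generated by $\bT$ and the $U_t$, and let $X=\mathrm{Sp}\,\cH$. The curve $X$ is finite and flat over the disc, and it has a single point $x$ above $0$. Hence shrinking the disc brings $X$ inside any given neighbourhood of $x$. We may thus assume that the $U_t$ are units, and define $\Phi_j\in\cH^\times$ by
\[U_t=\prod_j\unr(\Phi_jq^{1-j})(t_j).\]
We have $\Phi_j(x)=\varphi_j$, and we may assume that $\Phi_j/\Phi_l$ avoids the values $1$ and $q$ for $j\neq l$. We extend $\bT\to\cH$ to $\tT$ by $\zeta\mapsto is$, which is how $\zeta$ acts on $L_i\otimes A$.

\begin{lem}\label{lem:classical}
Let $k$ be a sufficiently large arithmetic integer in the disc. Then $\cF^\flat/(s-k)$ consists of classical forms of weight $\lambda+k\omega$ at $\sigma$, and $\cH$ acts semisimply on it. At a point $x'\in X$ above $k$, the local factor at $\wp$ has the parameters (\ref{eq:eigen}), and these satisfy (\ref{eq:gen}). Moreover $X$ is reduced, and the points above such integers are Zariski-dense in $X$.
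\end{lem}
\begin{proof}
For $\phi\in\cF^\flat/(s-k)$, the vector $\phi(\ell)\in Y^{\an}$ is $N_0$-fixed and of weight $\lambda+k\omega$. Put $\theta=\mathsf f^{\kappa}$, where $\mathsf f\in\fg$ is the elementary matrix in position $(i+1,i)$ and $\kappa=\lambda_i-\lambda_{i+1}+k+1$. The element $\theta$ gives a singular vector in the Verma module of weight $\lambda+k\omega$. So on highest weight vectors of this weight it commutes with upper unipotent matrices. Also $t_0\theta t_0^{-1}=\varpi^{-\kappa}\theta$. Therefore $\theta\phi(\ell)\in Y^{N_0}$ and
\[\theta\big((U\phi)(\ell)\big)=\lambda(t_0)^{-1}\varpi^{\kappa}\sum_{u\in N_0/t_0N_0t_0^{-1}}ut_0\,\theta\phi(\ell).\]
The operator $\sum ut_0$ on $Y^{N_0}$ is bounded and independent of $k$. So if $\theta\phi(\ell)\neq0$ for some $\phi$, then $U$ has an eigenvalue of size $O(|\varpi|^k)$ on $\cF^\flat/(s-k)$. This is impossible for large $k$, because $U$ is a unit on the affinoid $X$.

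Thus $\theta\phi(\ell)=0$. The corresponding relations for the other simple roots already hold in $L_i$. Hence $\phi$ is the restriction of a $\fg$-linear map $f:L(\lambda+k\omega)\to Y^{\an}$, that is, of a classical form. This form is fixed by $P_0$ by equivariance, and by $N_1^-$ by analyticity. Since $\omega^s$ is trivial on $T^+$, the map $U_t\phi$ is the restriction of $\omega(t)^kU_tf$. This gives the parameters (\ref{eq:eigen}). They satisfy (\ref{eq:gen}) within each of the two blocks by our choice of the disc, and between the blocks because $k$ is large.

So every summand in (A2) to which $\cF^\flat/(s-k)$ has a non-zero projection has generic parameters. By \S~\ref{sec:prel}, $\cH$ acts semisimply on $\cF^\flat/(s-k)$. A nilpotent element of $\cH$ therefore vanishes on infinitely many fibres of the free module $\cF^\flat$, and is zero. The density holds because each irreducible component of $X$ surjects onto the disc.
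\end{proof}

\begin{prop}\label{prop:tangent}
There is an injection $T_xX\hookrightarrow\cV$ such that $\partial\vert_{T_xX}$ is induced by $\tT\to\cH$, and $\nu_\sigma(T_xX)\subset\cN_I$. If $d_I\leq1$, then $X$ is smooth at $x$ and $\nu_\sigma(T_xX)=\cN_I$.
\end{prop}
\begin{proof}
The operators $T_w^{(j)}$ are power bounded. By Lemma \ref{lem:classical} and \cite[Prop.~7.1.1]{Ch04}, after shrinking the disc, the Galois representations at the classical points are interpolated by a continuous pseudocharacter with values in $\cH$. It is conjugate self-dual and unramified outside $S$, by density. As $\rho$ is absolutely irreducible, after shrinking again it is the trace of a representation $\rho_X$ over $\cH$ with absolutely irreducible fibres (\cite[\S\S~1.4, 4.3]{BC09}). Choose a basis in which the fibre at $x$ is integral. Shrinking once more, we may assume by compactness of the Galois group that $|\rho_X(g)-\rho(g)|<1$ on $X$ for all $g$. The restriction $r_X$ of $\rho_X$ to $\Gal(\overline K/K)$ then comes from a morphism $X\to\fX_{\overline r}$.

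By Lemma \ref{lem:classical} and (A3), Proposition \ref{prop:local} applies to $X$. At the $p$-adic places not above $\wp$, the classical fibres are de Rham with constant weights. So Step 1 in the proof of that proposition shows that the first order deformations coming from $X$ are de Rham there. We obtain a map $T_xX\to\cV$, with $\nu_\sigma(T_xX)\subset\cN_I$. It is compatible with $\partial$ on $\bT$ by construction, and on $\zeta$ because $\tr\nu_\sigma(v)=i\,v(s)$. A vector in its kernel kills $\bT$, $s$ and the $\Phi_j$, by Proposition \ref{prop:local}(iii), hence is zero.

By Proposition \ref{prop:selmer} we get $1\leq\dim T_xX\leq\dim\cN_I$. The last assertion follows from Lemma \ref{lem:linear}(i).
\end{proof}

\subsection{Extensions and derivations}

We express $\cE$ in terms of derivations of the Hecke algebra, and compare $\cE_{\fR,i}$ with the tangent space of the eigencurve.\bigskip

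Put $Q=Y^{\an}/\Pi_\sigma$. Sending the class of $y$ to the map $b\mapsto by$ defines an injection
\begin{equation}\label{eq:Q}
Q[\tm]\hookrightarrow\Hom_E(\tm/\tm^2,\Pi_\sigma),
\end{equation}
which is equivariant for $\fg$ and $\GL_n(K)$.

\begin{lem}\label{lem:ext}
The connecting map $\Hom_\fg(L,Q[\tm])\to\Ext^1_\fg(L,\Pi_\sigma)$ is an isomorphism.
\end{lem}
\begin{proof}
By (A1), $\Hom_E(L,Y^{\an})$ is a sum of copies of the space of locally $K$-analytic functions on $\Iw$. Its Lie algebra cohomology is the de Rham cohomology of $\Iw$, which vanishes in degree $1$ by the Poincar\'e lemma. So $\Ext^1_\fg(L,Y^{\an})=0$, and we have an exact sequence of smooth representations and $\tT$-modules
\[0\longrightarrow\cS\longrightarrow\Hom_\fg(L,Q)\longrightarrow\Ext^1_\fg(L,\Pi_\sigma)\longrightarrow0,\]
where $\cS$ is the quotient of $\Hom_\fg(L,Y^{\an})$ by its $\tm$-torsion. By (A1) and (A2), $\cS$ is admissible, it is semisimple over $\tT$, and $\cS[\tm]=0$. This gives the injectivity.

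The ideal $\tm$ kills the last term. Let $\psi\in\Hom_\fg(L,Q)$, and let $J$ be a compact open subgroup fixing $\psi$. Then $\tm\psi$ lies in the finite dimensional space $\cS^J$. Choose $b\in\tm$ acting as the identity on $\cS^J$. The element $\psi-b\psi$ is killed by $\tm$ and has the same image as $\psi$.
\end{proof}

Lemma \ref{lem:ext} identifies $\cE$ with the space of maps $\pi_\wp\otimes L\to Q[\tm]$ which are equivariant for $\fg$ and $\GL_n(K)$. With (\ref{eq:Q}) we obtain an embedding
\begin{equation}\label{eq:embed}
\cE\subset\Hom_E(\tm/\tm^2,H)=H\otimes\Der.
\end{equation}
Since $\pi_\wp\otimes L$ is irreducible, an element $\eta$ of the right hand side lies in $\cE$ as soon as, for one non-zero $w\in\pi_\wp\otimes L$, there is $y\in Y^{\an}$ with $by=\eta(b)(w)$ for all $b\in\tm$. An element $\eta\in\cE$ lies in $\cE^0$ if and only if $\eta(\zeta)=0$.

\begin{prop}\label{prop:key}
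Let $\fR$, $i$ and $X$ be as in \S~\ref{sec:curve}. Inside $H\otimes\Der$ we have $\cE_{\fR,i}\subset H\otimes T_xX$, with equality if $X$ is smooth at $x$.
\end{prop}
\begin{proof}
Taking the coefficient of $s$ identifies the $A/s^2$-linear maps $\widetilde L_i\to Y\otimes A/s^2$ with the $E$-linear maps $\widetilde L_i\to Y$. In this way
\[\cM:=\cF^\flat/s^2\ \subset\ \cF(A/s^2)\ \subset\ \Hom_{P_0}(\widetilde L_i,Y^{\an}),\]
compatibly with $\tT$ and the $U_t$. Let $\fM\subset\cH$ be the maximal ideal of $x$. For $\iota\in H$, let $\phi_\iota$ be the composition of $\widetilde L_i\to L$ with $l\mapsto\iota(f_\fR\otimes l)$. The map $\iota\mapsto\phi_\iota$ is injective, with values in $\cM[\fM]$.\bigskip

\textbf{Step 1}: We show that $\eta\in H\otimes\Der$ lies in $\cE_{\fR,i}$ if and only if there is $\phi\in\cM$ such that
\begin{equation}\label{eq:lift}
b\phi=\phi_{\eta(b)}\quad\text{for all }b\in\tm.
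\end{equation}
For $\eta\in\cE$, the class $\eta(f_\fR)$ is in the kernel of (\ref{eq:res}) if and only if the corresponding map $\widetilde L_i\to L\to Q[\tm]$ lifts to a $\fp_i$-linear map $\phi:\widetilde L_i\to Y^{\an}$. By (\ref{eq:Q}), to be such a lift means exactly that (\ref{eq:lift}) holds. Also, (\ref{eq:lift}) forces $\eta\in\cE$, by the criterion after (\ref{eq:embed}) applied to $w=f_\fR\otimes\ell$.

It remains to see that a solution of (\ref{eq:lift}) in $\Hom_{\fp_i}(\widetilde L_i,Y^{\an})$ gives a solution in $\cM$. This space is a smooth representation of $P$, so we may first average $\phi$ over $P_0$. Next we apply a large power of $U(x)^{-1}U$, which brings it into $\cF(A/s^2)$ by Lemma \ref{lem:oc}(iii). Finally we project onto the direct factor $\cM$. Each of the three operations commutes with $\tT$ and fixes every $\phi_\iota$, so it preserves (\ref{eq:lift}).\bigskip

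\textbf{Step 2}: We prove the inclusion.\\
The map $T_xX\to\Der$ is injective by Propositions \ref{prop:selmer} and \ref{prop:tangent}. So $\tm/\tm^2\to\fM/\fM^2$ is onto, and $\tm$ generates the maximal ideal of the local Artinian ring $\cH/s^2$. If $\phi\in\cM$ satisfies (\ref{eq:lift}), it is killed by $\tm^2$, hence by $\fM^2$. Then $\eta$ factors through $\fM/\fM^2$, that is, $\eta\in H\otimes T_xX$.\bigskip

\textbf{Step 3}: We prove the equality when $X$ is smooth at $x$.\\
The local ring $\cH_\fM$ is then a discrete valuation ring. Let $u$ be a uniformizer and $v\in T_xX$ the vector with $v(u)=1$. The module $\cF^\flat_\fM$ has no $s$-torsion, so it is free over $\cH_\fM$. Hence $\cM$ is free over $\cH_\fM/s^2$, a ring of length at least $2$. Every element of $\cM$ killed by $u$ is therefore divisible by $u$. For $\iota\in H$, write $\phi_\iota=u\phi$ with $\phi\in\cM$. Then $b\phi=v(b)\phi_\iota$ for all $b\in\tm$, so $\iota\otimes v\in\cE_{\fR,i}$ by Step 1.
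\end{proof}

\subsection{Main results}

We now put the local and global computations together.

\begin{thm}\label{thm:main}
Assume Hypothesis \ref{hyp}. Then $\bD_\sigma(\Pi)$ is a filtered $\varphi^f$-module, and it is isomorphic to $H\otimes D_\sigma\cong D_\sigma^{\oplus m}$.
\end{thm}
\begin{proof}
By Proposition \ref{prop:selmer} we may regard $\cV$ as a subspace both of $\Der$ and of $\End_E(D_\sigma)$. By Propositions \ref{prop:tangent} and \ref{prop:key}, every $\cE_I$ lies in $H\otimes\cV$, and inside $H\otimes\End_E(D_\sigma)$ we have
\[\cE_I\subset H\otimes\cN_I,\qquad\text{with equality if }d_I\leq1.\]
The condition $d_I\leq 1$ always holds when $|I|=1$, so $\cE_{\{j\}}=H\otimes\cN_{\{j\}}$. By Lemma \ref{lem:linear}(ii) we get $\cE_i=H\otimes\fr_i$ for all $i$. Since $\partial_v(\zeta)=\tr\nu_\sigma(v)$, the subspace $\cE^0$ meets $\cE_1$ in the kernel of $1\otimes\tr$. Lemma \ref{lem:linear}(iii) now gives an isomorphism $H\otimes D_\sigma\xrightarrow{\sim}\cE_1$ which sends $H\otimes Ee_j$ onto $\cE_{\{j\}}$ and $H\otimes F_i$ onto $\cE_1\cap\cE_i\cap\cE^0$.
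\end{proof}

\begin{cor}\label{cor:main}
Let $\Pi$ and $\Pi'$ be the locally $\Qp$-analytic representations attached to two sets of global data as in \S~\ref{sec:global}, with the same $n$, $K$ and $E$, both satisfying Hypothesis \ref{hyp}. Let $r$ and $r'$ be the two local Galois representations. If $\Pi\cong\Pi'$, in particular if the two Banach eigenspaces are isomorphic, then $D_\sigma\cong D'_\sigma$ as filtered $\varphi^f$-modules for every $\sigma\in\Sigma$. If moreover $K=\Qp$, then $r\cong r'$.
\end{cor}
\begin{proof}
The locally algebraic vectors show that $m=m'$, and that the Frobenius eigenvalues and the Hodge--Tate weights agree. The embedding $\sigma$ was arbitrary, so Theorem \ref{thm:main} gives
\[D_\sigma^{\oplus m}\cong\bD_\sigma(\Pi)\cong\bD_\sigma(\Pi')\cong(D'_\sigma)^{\oplus m}\]
for every $\sigma$. The Krull--Schmidt theorem holds for filtered $\varphi^f$-modules over $E$, since idempotents split and endomorphism algebras are finite dimensional. Hence $D_\sigma\cong D'_\sigma$. When $K=\Qp$ we have $D_\sigma=D_{\cris}(r)$, and $D_{\cris}$ is fully faithful on crystalline representations.
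\end{proof}

\end{document}
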